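\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem,parskip}
\usepackage[linktocpage=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\wt}{\,\overline{\otimes}\,}
\newcommand{\Nh}{\widehat{\mathcal{N}}}

\begin{document}

\title{Banach space isomorphisms preserve nuclearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

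\begin{abstract}
We prove that a $C^*$-algebra which is isomorphic, as a Banach space, to a
complemented subspace of a nuclear $C^*$-algebra is nuclear. More generally, a
von Neumann algebra $\M$ of any type is injective if its predual is isomorphic
to a complemented subspace of the predual of an injective algebra $\N$. Both
statements were known for completely bounded maps. When $\M$ is properly
infinite and $\N$ is arbitrary, we turn any bounded normal factorization of
$\Id_\M$ through $\N$ into a completely bounded one
\[
  \M \longrightarrow (\N \oplus \N^\op) \wt \B(H) \longrightarrow \M.
\]
As a corollary, for properly infinite algebras with separable predual, Banach
isomorphism and complete isomorphism of preduals agree up to opposite algebras.
\end{abstract}

\maketitle

\section*{\bf Introduction}

This article shows that nuclearity can be read off from the Banach space
underlying a $C^*$-algebra. We begin with the notions and the known theorems on
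which the proof relies, together with the earlier work on the problem. The
results are stated at the end of this introduction.

\subsection*{\it Injectivity and nuclearity.}
A von Neumann algebra $\M \subset \B(H)$ is \emph{injective} if it is the range
of a projection of norm one on $\B(H)$. Injectivity passes to corners, opposite
algebras, direct products, tensor products with $\B(H)$ and weak closures of
increasing unions. If a corner $f \M f$ is injective, so is the direct summand
given by the central support of $f$. By the work of Connes \cite{Con76} and
Choi and Effros \cite{CE77}, a $C^*$-algebra $A$ is nuclear if and only if
$A^{**}$ is injective. We will use the following theorem of Haagerup, which
refines results of Christensen and Sinclair \cite{CS94} and Pisier
\cite{Pis96}. See \cite[Theorem 23.7, Corollary 22.19]{Pis20a} and
\cite[Remark 1.4]{Pis20b}.
\begin{enumerate}[label=(H)]
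  \item If $\Id_\M = v \circ u$ for completely bounded maps
  $u: \M \to \B(H)$ and $v: \B(H) \to \M$, then $\M$ is injective.
\end{enumerate}

\subsection*{\it Isomorphisms of operator algebras.}
Linear isomorphisms forget a great deal. Kirchberg \cite{Kir95} showed that the
separable nuclear $C^*$-algebras which are not of type I are all isomorphic to
the CAR algebra. By (H), \emph{complete} isomorphisms preserve injectivity and
nuclearity. For maps that are only bounded this fails for von Neumann algebras:
Pisier \cite{Pis20b} proved that the free group factors are isomorphic to
$\B(\ell_2)$ as Banach spaces. Positive results for bounded maps concern
projections from $\B(H)$ onto a subalgebra \cite{HP93, CS94}, where the
inclusion is multiplicative. Preduals are known to retain information on the
type and to separate many injective algebras from one another, see
\cite{HRS03} and the recent papers \cite{HS26, GHZ26}. To our knowledge it has
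remained open whether a $C^*$-algebra isomorphic to a nuclear one must be
nuclear.

\subsection*{\it Normal factorizations.}
A linear map is \emph{normal} if it is weak-$*$ continuous. We say that $\M$
\emph{factors through} $\N$ if there are bounded normal maps $J: \M \to \N$ and
$K: \N \to \M$ with $K J = \Id_\M$. Equivalently, $\M_*$ is isomorphic to a
complemented subspace of $\N_*$. This property passes from $\M$ to its corners
and to the ranges of normal conditional expectations. An \emph{amplification}
of $\N$ is an algebra of the form $(\N \oplus \N^\op) \wt \B(H)$. A map $S$ is
\emph{column bounded} if
\[
  \Big\| \sum_k S(x_k)^* S(x_k) \Big\| \leq C \, \Big\| \sum_k x_k^* x_k \Big\|
\]
for all finite families. The letter $C$ will denote constants that depend only
on the maps involved and may change from line to line.

For a normal state $\varphi$ put $\|y\|_\varphi^2 = \varphi(y^* y + y y^*)$.
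The little Grothendieck inequality of Pisier \cite{Pis78} and Haagerup
\cite{Haa85}, in its version for normal maps, gives the following.
\begin{enumerate}[label=(G)]
  \item Let $S: \M \to \N$ be bounded and normal. For every normal state
  $\varphi$ of $\N$ there is a normal state $\psi$ of $\M$ such that
  $\|S x\|_\varphi \leq 2 \|S\| \, \|x\|_\psi$ for all $x \in \M$.
\end{enumerate}

\subsection*{\it Noncommutative $L_p$-spaces.}
These are needed only in Section \ref{S3}, for $p = 1, 2, 4$. We use Haagerup's
spaces $L_p(\N)$, with the trace functional $\tr$ on $L_1(\N) = \N_*$, and refer
to \cite{PX03} for their properties. The space $L_p(\N^\op)$ is $L_p(\N)$ with
the products reversed. For a finite family $(y_i)$ in $L_4(\N)$ let
\[
  [(y_i)] = \max \Big\{ \Big\| \sum_i y_i^* y_i \Big\|_2, \,
  \Big\| \sum_i y_i y_i^* \Big\|_2 \Big\}.
\]
If $\varepsilon_i$ are independent signs, then convexity and an expansion of the
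fourth moment give the Khintchine inequality
\begin{equation}
  \tag{K}
  [(y_i)] \leq \EE \, \Big\| \sum_i \varepsilon_i y_i \Big\|_4^2
  \leq \sqrt{3} \, [(y_i)].
\end{equation}
Let $D \in L_1(\N)$ be the density of a faithful normal state. By Kosaki's
theorem \cite{Kos84}, $\|y D^{1/4}\|_4$ is the norm of the complex interpolation
space halfway between the norms $\|y\|$ and $\|y D^{1/2}\|_2$. The same holds
with $D$ on the left.

\subsection*{\it Summary.}
Our main results are Theorem \ref{thm.main} and Corollary \ref{cor.nuclear}:
\begin{itemize}
  \item[] \emph{A von Neumann algebra that factors through an injective one is
  injective. A $C^*$-algebra isomorphic to a complemented subspace of a nuclear
  $C^*$-algebra is nuclear.}
\end{itemize}
The second statement requires the first in every type, since a bidual may have
non-injective summands of type III. Section \ref{S1} contains an extension
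lemma. In Section \ref{S2} we use it to prove that if $\M \wt \B(\ell_2)$
factors through $\N$, then $\M$ factors through an amplification of $\N$ by
\emph{completely bounded} normal maps. This handles all properly infinite
algebras without any modular theory. Finite algebras need a different argument,
which is given in Section \ref{S3}. The conclusions are drawn in Section
\ref{S4}.

The strategy resembles the transference method of Gonz\'alez-P\'erez
\cite{GP16}, which extends \cite{NR11, CdlS15} from amenable groups to amenable
actions. In that method an embedding is spread out along an amenable action, a
dual family of maps certifies that no norm is lost, and an ultrafilter limit
turns asymptotic identities into exact ones. We also move $J$ and
$K$ along an action and pass to a limit. In Section \ref{S2} the action is the translation of the rows and columns
of $\M \wt \B(\ell_2)$. In Section \ref{S3} it is the action of a dense subgroup
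of the unitary group on its Poisson boundary, which is amenable \cite{Zim78}
although the group need not be. No theorem of \cite{GP16} is used. The
additional difficulty is that ultrapowers of injective algebras are rarely
injective, so we must return from the limit to an amplification of $\N$.

Two ideas are borrowed. Sending row and column indices to infinity to
simplify an operator goes back to Arazy and Lindenstrauss \cite{AL75} and is
central in \cite{HRS03}. The decomposition of a limit algebra into corners along
a support projection was used by Raynaud and Xu \cite{RX03}.

\section{\bf Limits along an ultrafilter}
\label{S1}

Fix a free ultrafilter $\U$ on the positive integers. Given a von Neumann
algebra $\N$, let $\Nh = \ell_\infty(\N)^{**}$, and view $\N \subset \Nh$ as the
constant sequences. A bounded map from $\ell_\infty(\N)$ into a dual space has a
unique normal extension to $\Nh$. Let $E: \Nh \to \N$ be the normal extension of
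\[
  E\big( (y_i)_i \big) = \text{weak-$*$}\lim_{i,\U} y_i.
\]
It is unital, completely positive and $\N$-bimodular. Denote by $s$ its support
projection and put $s^\perp = 1 - s$. Then $E(y) = E(s y s)$, and $E$ is faithful
on $s \Nh s$.

The form $E(y^* s^\perp y')$ is an $\N$-valued semi-inner product on the right
$\N$-module $\Nh$. By Paschke's theorem \cite{Pas73} it can be realized by
columns over $\N$. That is, there are a Hilbert space $H$, a projection
$e = 1 \otimes e_0 \in \N \wt \B(H)$ with $e_0$ of rank one, and a right
$\N$-linear map $c: \Nh \to (\N \wt \B(H)) e$ such that
\begin{equation}
  \label{eq.c}
  c(y)^* c(y') = E(y^* s^\perp y').
\end{equation}
Here $\N$ is identified with the corner cut by $e$. The next lemma extends maps
from $\Nh$ to $\N \wt \B(H)$, which is injective whenever $\N$ is.

\begin{lemma}
  \label{lem.ext}
  Let $\PP$ be a von Neumann algebra, $f \in \PP$ a projection and
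  $L: \Nh \to f \PP$ a linear map. Suppose that for every normal state $\psi$
  of $\PP$ there is a normal state $\varphi$ of $\N$ with
  \begin{equation}
    \label{eq.dom}
    \psi\big( L(y)^* L(y) \big) \leq C \, \varphi\big( E(y^* y + y y^*) \big),
    \qquad y \in \Nh.
  \end{equation}
  \begin{enumerate}[label=\emph{(\roman*)}]
    \item There is a normal, column bounded map $L_c: \N \wt \B(H) \to f \PP$
    such that $L_c(c(y)) = L(s^\perp y)$.
    \item Suppose further that, for every $m$ and every normal state $\psi$ of
    $M_m(\PP)$, there is a normal state $\varphi$ of $M_m(\N)$ with
    \[
      \psi\big( [L(s^\perp y_k)^* L(s^\perp y_l)]_{k,l} \big)
      \leq C \, \varphi\big( [E(y_k^* s^\perp y_l)]_{k,l} \big),
      \qquad y_1, \dots, y_m \in \Nh,
    \]
    where $C$ does not depend on $m$. Then $L_c$ is completely bounded.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We have $E(s^\perp y y^* s^\perp) = 0$. So \eqref{eq.dom}, applied to
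  $s^\perp y$, reads
  \begin{equation}
    \label{eq.dom2}
    \psi\big( |L(s^\perp y)|^2 \big) \leq C \, \varphi\big( c(y)^* c(y) \big).
  \end{equation}
  Let $\mathcal{E}$ be the $\sigma$-strong closure of $c(\Nh)$. It is a weak-$*$
  closed right $\N$-module. The weak-$*$ closed right ideal that it generates is
  $q (\N \wt \B(H))$ for some projection $q$, and hence
  $\mathcal{E} = q (\N \wt \B(H)) e$.

  Represent $\PP$ in standard form. Let $\eta \in \mathcal{E}$ and choose a net
  with $c(y_\alpha) \to \eta$ $\sigma$-strongly. By \eqref{eq.dom2}, the net
  $L(s^\perp y_\alpha) \zeta$ is Cauchy for every vector $\zeta$. Its limit does
  not depend on the chosen net and has norm at most
  $C^{1/2} \|\eta\| \|\zeta\|$. This defines $L_c(\eta) \in f \PP$. For arbitrary
  $\eta \in \N \wt \B(H)$ set $L_c(\eta) = L_c(q \eta e)$. Then
  \[
    \psi\big( |L_c(\eta)|^2 \big) \leq C \, \varphi(e \eta^* \eta e).
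  \]
  Thus $L_c$ is $\sigma$-strongly continuous, hence normal. Summing this
  inequality over a finite family shows that $L_c$ is column bounded.

  Under the hypothesis of (ii), the same approximation gives
  \[
    \psi\big( [L_c(\eta_k)^* L_c(\eta_l)]_{k,l} \big)
    \leq C \, \varphi\big( [e \eta_k^* q \eta_l e]_{k,l} \big).
  \]
  Apply this to each row of an $m \times m$ matrix $\eta$ and add. We obtain
  $\psi(|(\Id \otimes L_c)(\eta)|^2) \leq C \|\eta\|^2$ for every $\psi$, which
  proves (ii).
\end{proof}

We will need two variants. First, the right hand side of \eqref{eq.dom} does not
change if $\N$ is replaced by $\N^\op$, and neither do $E$ and $s$. So the same
hypothesis gives a linear map $c': \Nh \to \N^\op \wt \B(H)$ and a normal,
column bounded map $L_c': \N^\op \wt \B(H) \to f \PP$ with
\begin{equation}
  \label{eq.cop}
  c'(y)^* c'(y) = E(y s^\perp y^*), \qquad L_c'(c'(y)) = L(y s^\perp).
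\end{equation}
Second, replacing both $\N$ and $\PP$ by their opposites gives the \emph{row
version} of the lemma. It involves a linear map $r: \Nh \to e (\N \wt \B(H))$
with
\begin{equation}
  \label{eq.r}
  r(y) \, r(y')^* = E(y s^\perp y'^*),
\end{equation}
and produces a normal map $L_r$ with $L_r(r(y)) = L(y s^\perp)$ when the
hypotheses hold with all products reversed. Enlarging $H$, we may use the same
Hilbert space throughout.

\section{\bf An asymptotic factorization}
\label{S2}

Let $\M$ be any von Neumann algebra and $\PP = \M \wt \B(\ell_2)$. We write
$e_{ij}$ for the matrix units of $1 \otimes \B(\ell_2)$, identify $\M$ with
$e_{11} \PP e_{11}$, and let $Z = e_{11} \PP$ be the first row. We will move this
row to infinity, which makes the factorization column bounded at the cost of an
error term. We will then move the column index to infinity. This removes the
error and gives complete boundedness.

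\begin{lemma}
  \label{lem.rows}
  Suppose that $\PP$ factors through $\N$. There are an amplification $\N_1$ of
  $\N$ and normal, column bounded maps $J_1: Z \to \N_1$ and $K_1: \N_1 \to Z$
  such that, for every $x \in \M$,
  \begin{equation}
    \label{eq.asinv}
    (K_1 J_1)(x e_{1j}) \, e_{j1} \longrightarrow x
    \quad \text{weak-$*$ as } j \to \infty.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $J: \PP \to \N$ and $K: \N \to \PP$ give the factorization. Define
  $V: Z \to \ell_\infty(\N)$ and $L: \ell_\infty(\N) \to Z$ by
  \[
    V(X) = \big( J(e_{i1} X) \big)_i, \qquad
    L(y) = \text{weak-$*$}\lim_{i,\U} \, e_{1i} K(y_i),
  \]
  and extend $L$ normally to $\Nh$. Clearly $L V = \Id_Z$.

  Given a normal state $\psi$ of $\PP$, apply (G) to $K$ to find $\varphi$. The
  function $X \mapsto \psi(X^* X)$ is weak-$*$ lower semicontinuous, so
  \[
    \psi\big( L(y)^* L(y) \big) \leq \lim_{i,\U} \psi\big( K(y_i)^* K(y_i) \big)
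    \leq C \, \varphi\big( E(y^* y + y y^*) \big)
  \]
  for $y \in \ell_\infty(\N)$. By Kaplansky's density theorem this extends to
  $y \in \Nh$. Hence $L$ satisfies \eqref{eq.dom}.

  Next, given a normal state $\varphi$ of $\N$, apply (G) to $J$ to find $\psi$.
  Since $\psi$ is normal, $\psi(e_{i1} X X^* e_{1i}) \to 0$ as $i \to \infty$.
  Therefore
  \begin{equation}
    \label{eq.V}
    \varphi\Big( E\big( V(X)^* V(X) + V(X) V(X)^* \big) \Big)
    \leq C \, \psi(X^* X), \qquad X \in Z.
  \end{equation}

  Put $\N_1 = (\N \oplus \N^\op) \wt \B(H)$ and
  \[
    J_1(X) = \big( c(V(X)), \, c'(s V(X)) \big), \qquad
    K_1(\eta, \eta') = L_c(\eta) + L_c'(\eta').
  \]
  The map $K_1$ is normal and column bounded by Lemma \ref{lem.ext}. By
  \eqref{eq.c} and \eqref{eq.cop}, the two components of $J_1(X)^* J_1(X)$ are
  dominated by $E(V(X)^* V(X))$ and $E(V(X) V(X)^*)$. So \eqref{eq.V} shows that
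  $J_1$ is also normal and column bounded. Moreover,
  \[
    K_1 J_1(X) = L\big( s^\perp V(X) \big) + L\big( s V(X) s^\perp \big)
    = X - L\big( s V(X) s \big).
  \]

  It remains to estimate the last term for $X = x e_{1j}$. Let
  $y_j = s V(x e_{1j}) s$. By \eqref{eq.V}, for every normal state $\varphi$,
  \[
    \varphi\big( E(y_j^* y_j + y_j y_j^*) \big)
    \leq C \, \psi(e_{j1} x^* x \, e_{1j}) \longrightarrow 0.
  \]
  The states $\varphi \circ E$ form a faithful family on $s \Nh s$ and the
  sequence $(y_j)$ is bounded. Hence $y_j \to 0$ $\sigma$-strongly-$*$. Applying
  (G) to the normal map $L$, we get $L(y_j) \to 0$ strongly-$*$. Finally,
  \[
    |\langle L(y_j) e_{j1} \zeta, \zeta' \rangle|
    \leq \|\zeta\| \, \|L(y_j)^* \zeta'\| \longrightarrow 0
  \]
  for all vectors $\zeta, \zeta'$, which gives \eqref{eq.asinv}.
\end{proof}

We are now ready for the main result of this section.

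\begin{theorem}
  \label{thm.cb}
  Let $\M$ and $\N$ be von Neumann algebras such that $\M \wt \B(\ell_2)$
  factors through $\N$. Then there are an amplification $\N_2$ of $\N$ and
  normal, completely bounded maps
  \[
    \M \xrightarrow{\ \Psi \ } \N_2 \xrightarrow{\ \Theta \ } \M
  \]
  with $\Theta \Psi = \Id_\M$.
\end{theorem}

\begin{proof}
  Take $\N_1, J_1, K_1$ from Lemma \ref{lem.rows}. In this proof $E$, $s$ and $r$
  are the objects of Section \ref{S1} for the algebra $\N_1$. Define
  \[
    V(x) = \big( J_1(x e_{1j}) \big)_j, \qquad
    L(y) = \text{weak-$*$}\lim_{j,\U} \, K_1(y_j) e_{j1} \in \M,
  \]
  for $x \in \M$ and $y \in \ell_\infty(\N_1)$, and extend $L$ normally to
  $\Nh_1$. By \eqref{eq.asinv}, $L V = \Id_\M$. Since $J_1$ is column bounded,
  the partial sums of $\sum_j |J_1(x e_{1j})|^2$ are bounded by $C \|x\|^2$. So
  the terms tend to $0$ weak-$*$, and $E(V(x)^* V(x)) = 0$. That is,
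  \begin{equation}
    \label{eq.Vs}
    V(x) = V(x) s^\perp.
  \end{equation}

  Let $f_{kl}$ be the matrix units of $M_m$. Column boundedness says that the
  normal maps
  \[
    Y \longmapsto \sum_k f_{k1} \otimes K_1(Y_{k1}), \qquad
    X \longmapsto \sum_k f_{k1} \otimes J_1(e_{11} X_{k1}),
  \]
  defined on $M_m(\N_1)$ and $M_m(\PP)$, are bounded uniformly in $m$. We apply
  (G) to each of them.

  \emph{The map $\Theta$.} Let $\psi$ be a normal state of $M_m(\M)$, regarded as
  a state of $M_m(\PP)$ supported in that corner. By (G) there is a normal state
  $\varphi$ of $M_m(\N_1)$ such that, for $z_1, \dots, z_m \in \N_1$,
  \[
    \psi\big( [K_1(z_k) K_1(z_l)^*]_{k,l} \big)
    \leq C \, \varphi\Big( [z_k z_l^*]_{k,l}
    + f_{11} \otimes \sum_k z_k^* z_k \Big).
  \]
  The left hand side can only decrease if each $K_1(z_k)$ is replaced by
  $K_1(z_k) e_{j1}$. Passing to the limit along $\U$, and then to $\Nh_1$ as in
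  the previous proof, we get
  \[
    \psi\big( [L(y_k) L(y_l)^*]_{k,l} \big)
    \leq C \, \varphi\Big( [E(y_k y_l^*)]_{k,l}
    + f_{11} \otimes \sum_k E(y_k^* y_k) \Big)
  \]
  for $y_1, \dots, y_m \in \Nh_1$. The case $m = 1$ is the row version of
  \eqref{eq.dom}. If each $y_k$ is replaced by $y_k s^\perp$, the last sum
  vanishes and we obtain the row version of the hypothesis in Lemma
  \ref{lem.ext}(ii). Thus $\Theta = L_r$ is a normal, completely bounded map from
  $\N_2 = \N_1 \wt \B(H)$ to $\M$. Note that $\N_2$ is an amplification of $\N$.

  \emph{The map $\Psi$.} Set $\Psi(x) = r(V(x))$. By \eqref{eq.Vs},
  \[
    \Theta \Psi(x) = L(V(x) s^\perp) = L(V(x)) = x.
  \]
  Let $\varphi$ be a normal state of $M_m(\N_1)$. By (G) there is a normal state
  $\psi$ of $M_m(\PP)$ such that, for $X_1, \dots, X_m \in Z$,
  \[
    \varphi\big( [J_1(X_k) J_1(X_l)^*]_{k,l} \big)
    \leq C \, \psi\Big( [X_k X_l^*]_{k,l}
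    + f_{11} \otimes \sum_k X_k^* X_k \Big).
  \]
  Take $X_k = x_k e_{1j}$ with $x_k \in \M$. Then $X_k X_l^* = x_k x_l^*$ for
  every $j$, while $X_k^* X_k \to 0$ weak-$*$ as $j \to \infty$. Using
  \eqref{eq.r} and \eqref{eq.Vs}, we conclude that
  \[
    \varphi\big( [\Psi(x_k) \Psi(x_l)^*]_{k,l} \big)
    \leq C \, \psi\big( [x_k x_l^*]_{k,l} \big).
  \]
  For $m = 1$ this shows that $\Psi$ is normal. Adding the inequality over the
  columns of a matrix $x \in M_m(\M)$ gives
  $\|(\Id \otimes \Psi)(x)\|^2 \leq C \|x\|^2$. So $\Psi$ is completely bounded.
\end{proof}

\section{\bf Averaging over the Poisson boundary}
\label{S3}

A finite algebra does not contain infinitely many equivalent orthogonal rows. We
will translate by unitaries instead, and a random walk will take the place of an
invariant mean. In this section $\M$ is of type $\mathrm{II}_1$ with separable
predual, $\tau$ is a faithful normal tracial state and $T$ is the center-valued
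trace. We write $s(x)$ for the support of $|x|$, which has the same trace as the
support of $|x^*|$.

\begin{definition}
  A linear map $w: \M \to L_4(\A)$, where $\A$ is a von Neumann algebra, is
  \emph{admissible} if, for all finite families $(y_i)$ and all $x$ in $\M$,
  \begin{align}
    \Big\| \sum_i w(y_i)^* w(y_i) \Big\|_2
      &\leq C \, \Big\| \sum_i y_i^* y_i \Big\|_2, \label{eq.A1}\\
    \|x\|_2^2 &\leq C \, \tau(s(x))^{1/2} \, \|w(x)\|_4^2. \label{eq.A2}
  \end{align}
  It is \emph{asymptotically invariant} along a sequence of unitaries $(t_j)$ of
  $\M$ if, for all $x, y \in \M$ and all unitaries $u \in \M$,
  \begin{equation}
    \label{eq.A3}
    \lim_j \big\| w(u x t_j)^* w(u y t_j) - w(x t_j)^* w(y t_j) \big\|_2 = 0.
  \end{equation}
\end{definition}

We start with two elementary lemmas.

\begin{lemma}
  \label{lem.trunc}
  Let $\varphi$ be a faithful normal state of $\N$ with density $D$. Let
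  $y \in \N$ and $\alpha = \max\{ \|y D^{1/4}\|_4, \|D^{1/4} y\|_4 \}$. For every
  $t > 0$ we can write $y = y_1 + y_2$ with $\|y_1\| \leq 2t$ and
  $\|y_2\|_\varphi \leq \alpha^2 / t$.
\end{lemma}

\begin{proof}
  We may assume $\alpha > 0$. The function
  $\pi(h) = \inf\{ \varphi(b) : b \geq 0, \, b \geq h \}$ is sublinear on the
  self-adjoint part of $\N$. By the Hahn--Banach theorem there is a linear
  functional $\psi \leq \pi$ which agrees with $\pi$ at $y^* y - t^2$. The
  inequality $\psi \leq \pi$ forces $0 \leq \psi \leq \varphi$. So $\psi$ has
  density $D^{1/2} z D^{1/2}$ for some $0 \leq z \leq 1$ in $\N$. Since
  $\|D^{1/4} z D^{1/4}\|_2^2 = \psi(z) \leq \psi(1)$,
  \[
    \psi(y^* y) = \tr\big( D^{1/4} y^* y D^{1/4} \cdot D^{1/4} z D^{1/4} \big)
    \leq \alpha^2 \, \psi(1)^{1/2}.
  \]
  Hence $\pi(y^* y - t^2) \leq \alpha^4 / 4 t^2$. The same holds for $y y^*$. We
  can therefore choose $b, b' \geq 0$ with
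  \[
    y^* y \leq t^2 + b, \qquad y y^* \leq t^2 + b', \qquad
    \varphi(b + b') \leq \alpha^4 / t^2.
  \]
  Let $g = t (t^2 + b)^{-1/2}$ and $g' = t (t^2 + b')^{-1/2}$, so that
  $\|y g\| \leq t$ and $\|g' y\| \leq t$. Put
  \[
    y_1 = y g + g' y (1 - g), \qquad y_2 = (1 - g') y (1 - g).
  \]
  Then $\|y_1\| \leq 2t$ and
  $y_2^* y_2 \leq ((t^2 + b)^{1/2} - t)^2 \leq b$. Likewise
  $y_2 y_2^* \leq b'$.
\end{proof}

\begin{lemma}
  \label{lem.form}
  Let $Q: \M \times \M \to L_2(\A)$ be sesquilinear, with all matrices
  $[Q(x_k, x_l)]_{k,l}$ positive and $\|Q(x,y)\|_2 \leq C \|x\|_4 \|y\|_4$.
  \begin{enumerate}[label=\emph{(\roman*)}]
    \item There is a linear map $w: \M \to L_4(\A \wt \B(\ell_2))$ such that
    $w(x)^* w(y) = Q(x,y) \otimes e_{11}$.
    \item If $Q(x,y)$ depends only on $x^* y$, there is a $*$-homomorphism
    $\rho: \M \to \A \wt \B(\ell_2)$ such that $w(z x) = \rho(z) w(x)$.
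  \end{enumerate}
\end{lemma}

\begin{proof}
  Choose $x_n \in \M$ with dense span in $L_4(\M)$ and
  $\sum_n \|x_n\|_4 < \infty$. The element
  $a = \sum_{k,l} Q(x_k, x_l) \otimes e_{kl}$ of $L_2(\A \wt \B(\ell_2))$ is
  positive. Set $w(x_n) = a^{1/2} (1 \otimes e_{n1})$. The identity in (i) holds
  for the $x_n$. It shows that $w$ extends linearly and continuously to $\M$.

  For (ii), consider the rows $R_z = (w(z x_n))_n$. Positivity gives
  $R_z^* R_z \leq \|z\|^2 R_1^* R_1$. So $R_z = \rho(z) R_1$ for a unique
  $\rho(z) \in \A \wt \B(\ell_2)$ with $\rho(z) = \rho(z) P$, where $P$ is the
  supremum of the left supports of the $w(x)$. By continuity
  $w(z x) = \rho(z) w(x)$ for all $x$, and so $\rho(z) = P \rho(z)$. Uniqueness
  shows that $\rho$ is linear and multiplicative. It preserves adjoints because
  $Q(y, z x) = Q(z^* y, x)$.
\end{proof}

The next proof uses a theorem of Goldstein \cite{Gol93}, see also \cite{HL98}.
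It states that if $B$ is a bounded bilinear form on a $C^*$-algebra, and
$B(a,b) = 0$ whenever $a, b$ are self-adjoint and $a b = 0$, then
$B(a,b) = \omega_1(a b) + \omega_2(b a)$ for some bounded functionals
$\omega_1, \omega_2$.

\begin{lemma}
  \label{lem.boundary}
  Suppose that $\M$ factors through an injective algebra $\N$. After replacing
  $\M$ by a nonzero corner, there are an injective algebra $\A$ and an admissible
  map $w: \M \to L_4(\A)$ which is asymptotically invariant along some sequence
  of unitaries.
\end{lemma}

\begin{proof}
  \emph{Step 1: passage to $L_4$.} Let $J, K$ give the factorization. The
  subspace $K_*(\M_*)$ of $\N_*$ is separable, so $K(y) = K(p y p)$ for a
  $\sigma$-finite projection $p$. Replacing $\N$ by $p \N p$, we assume that $\N$
  is $\sigma$-finite. By (G) there is a normal state $\varphi$ of $\N$, which we
  may take faithful, with $\|K y\|_2 \leq C \|y\|_\varphi$. By (G) again,
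  $\|J x\|_\varphi \leq C \|x\|_\psi$ for a normal state $\psi$ of $\M$. Let
  $f \neq 0$ be a spectral projection of the density of $\psi$ on which that
  density is bounded. Replacing $\M$ by $f \M f$ and $K$ by $f K(\cdot) f$, we
  have
  \[
    \|K y\|_2 \leq C \|y\|_\varphi, \qquad \|J x\|_\varphi \leq C \|x\|_2.
  \]
  Let $D$ be the density of $\varphi$ and define
  \[
    J_0(x) = \big( J(x) D^{1/4}, \, D^{1/4} J(x) \big) \in L_4(\N \oplus \N).
  \]
  Interpolation gives $\|J_0 x\|_4 \leq C \|x\|_4$. For a lower bound, let
  $\delta = \tau(s(x))$ and decompose $J x = y_1 + y_2$ by Lemma
  \ref{lem.trunc}. Since $x = K(y_1) s(x) + K(y_2) s(x)$,
  \[
    \|x\|_2 \leq C \big( t \, \delta^{1/2} + \|J_0 x\|_4^2 / t \big).
  \]
  Optimizing in $t$ shows that $J_0$ satisfies \eqref{eq.A2}.

  Let $\A_0 = (\N \oplus \N) \oplus (\N \oplus \N)^\op$, and define
  $J_1(x) = (J_0 x, J_0 x) \in L_4(\A_0)$. As products are reversed in the second
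  summand,
  \begin{equation}
    \label{eq.double}
    [(J_0 y_i)] \leq \Big\| \sum_i |J_1 y_i|^2 \Big\|_2
    \leq \sqrt{2} \, [(J_0 y_i)] \leq C \, [(y_i)].
  \end{equation}
  The last inequality follows from (K).

  \emph{Step 2: a stationary form.} Let $\Gamma$ be a countable subgroup of the
  unitary group of $\M$ which is dense for $\|\cdot\|_2$, and hence for
  $\|\cdot\|_4$. Let $\mu$ be a probability measure with support $\Gamma$, and
  $\mu_n = \frac{1}{n} \sum_{k=1}^n \mu^{*k}$. By the mean ergodic theorem,
  \begin{equation}
    \label{eq.erg}
    \sum_u \mu_n(u) \, u a u^* \longrightarrow T(a) \quad \text{in } L_2(\M),
    \qquad a \in \M.
  \end{equation}
  Define, as a weak limit in $L_2(\A_0)$,
  \[
    Q(x,y) = \lim_{n,\U} \sum_u \mu_n(u) \, J_1(u x)^* J_1(u y).
  \]
  This form satisfies the hypotheses of Lemma \ref{lem.form}. Let $w$ be the
  resulting map. It takes values in $L_4(\A)$ for the injective algebra
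  $\A = \A_0 \wt \B(\ell_2)$. Since $\|\mu_n * \mu - \mu_n\|_1 \leq 2/n$,
  \begin{equation}
    \label{eq.stat}
    Q(x,y) = \sum_u \mu(u) \, Q(u x, u y).
  \end{equation}

  Apply \eqref{eq.double} to the family $(\mu_n(u)^{1/2} u y_i)_{u,i}$ and use
  \eqref{eq.erg}. We get
  \[
    \Big\| \sum_i Q(y_i, y_i) \Big\|_2
    \leq C \max\Big\{ \Big\| \sum_i y_i^* y_i \Big\|_2, \,
    \Big\| T\Big( \sum_i y_i y_i^* \Big) \Big\|_2 \Big\}.
  \]
  This is \eqref{eq.A1}, because $T(y y^*) = T(y^* y)$. To prove \eqref{eq.A2},
  let $\nu$ be a finitely supported probability measure on $\Gamma$ and
  $S = \sum_u \varepsilon_u \nu(u)^{1/2} u x$. Then $s(S) \leq s(x)$. By
  \eqref{eq.A2} for $J_0$, (K) and \eqref{eq.double},
  \[
    \|x\|_2^2 = \EE \|S\|_2^2
    \leq C \, \tau(s(x))^{1/2} \Big\| \sum_u \nu(u) \, |J_1(u x)|^2 \Big\|_2.
  \]
  The sums on the right form a convex set. The element $Q(x,x)$ lies in its weak
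  closure, hence in its norm closure. So $w$ is admissible.

  \emph{Step 3: approaching the boundary.} Let $g_1, g_2, \dots$ be independent
  with law $\mu$ and $t_j = g_j \cdots g_1$. Put $F(t) = Q(t,t)$. By
  \eqref{eq.stat}, $F(t_j)$ is a bounded martingale in the Hilbert space
  $L_2(\A_0)$. Its increments are orthogonal, so
  \[
    \EE \sum_j \sum_u \mu(u) \, \|F(u t_j) - F(t_j)\|_2^2 < \infty.
  \]
  Fix a sample path for which the double sum is finite. Then
  \begin{equation}
    \label{eq.diag}
    \|F(u t_j) - F(t_j)\|_2 \longrightarrow 0
  \end{equation}
  for $u \in \Gamma$. Since $\|F(u t) - F(u' t)\|_2 \leq C \|u - u'\|_4$, this
  holds for every unitary $u \in \M$.

  We claim that \eqref{eq.A3} holds along $(t_j)$. Take any unit vectors
  $\zeta_j \in L_2(\A_0)$ and any free ultrafilter $\mathcal{V}$, and set
  \[
    q(x,y) = \lim_{j,\mathcal{V}} \big\langle Q(x t_j, y t_j), \zeta_j \big\rangle.
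  \]
  It suffices to show that $q(u x, u y) = q(x,y)$ for all such choices. The form
  $q$ is bounded for $\|\cdot\|_4$ and satisfies \eqref{eq.stat}. By
  \eqref{eq.diag}, $q(u,u) = q(1,1)$ for all unitaries $u$. Let $e, e'$ be
  orthogonal projections and take $u = z e + z' e' + (1 - e - e')$ with
  $|z| = |z'| = 1$. The coefficient of $\bar{z} z'$ gives $q(e, e') = 0$. By the
  spectral theorem, $q(a,b) = 0$ when $a, b$ are self-adjoint and $a b = 0$.
  Goldstein's theorem now yields
  \[
    q(x,y) = \omega_1(x^* y) + \omega_2(y x^*).
  \]
  The form $q$ is separately normal, and the normal and singular functionals are
  both $\M$-bimodules. So we may replace $\omega_1, \omega_2$ by their normal
  parts. Identity \eqref{eq.stat} with $x = 1$ gives
  $\omega_2(y) = \sum_u \mu(u) \, \omega_2(u y u^*)$. By \eqref{eq.erg},
  $\omega_2 = \omega_2 \circ T$, so $\omega_2$ is tracial. Therefore $q(x,y)$
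  depends only on $x^* y$, and the claim follows.
\end{proof}

Asymptotic invariance gives an exact bimodule in the ultrapower of $L_2(\A)$. We
return to $\A$ by taking weak limits of the products $w w^*$.

\begin{lemma}
  \label{lem.central}
  Let $w: \M \to L_4(\A)$ be admissible and asymptotically invariant along
  $(t_j)$. There is a linear map $\Phi: \M \to L_2(\A)$ such that
  \begin{enumerate}[label=\emph{(\roman*)}]
    \item all matrices $[\Phi(x_k^* x_l)]_{k,l}$ are positive,
    \item $\|\Phi(a)\|_2 \leq C \|a\|_2$ for $a \in \M$, and
    $\|e\|_2 \leq C \|\Phi(e)\|_2$ for every projection $e \in \M$.
  \end{enumerate}
  If $t_j = 1$ for all $j$ and $w(x) = \rho(x) w(1)$ for a $*$-homomorphism
  $\rho$, then $\Phi(a) = \rho(a) h$, where $h \in L_2(\A)_+$ commutes with
  $\rho(\M)$.
\end{lemma}

\begin{proof}
  In the Hilbert space ultrapower of $L_2(\A)$ along $\U$, consider the vectors
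  \[
    \{x, y\} = \big( w(x t_j) \, w(y t_j)^* \big)_j, \qquad x, y \in \M,
  \]
  and let $\mathcal{H}$ be their closed span. Their inner products are
  \[
    \big\langle \{x,y\}, \{x',y'\} \big\rangle
    = \lim_{j,\U} \tr\big( w(x' t_j)^* w(x t_j) \cdot w(y t_j)^* w(y' t_j) \big).
  \]
  By \eqref{eq.A3}, $\{x,y\} \mapsto \{u x, v y\}$ extends to a unitary of
  $\mathcal{H}$ for all unitaries $u, v \in \M$. Since unitaries span $\M$, the
  formula $a \{x,y\} b = \{a x, b^* y\}$ makes $\mathcal{H}$ an $\M$-bimodule.
  Projections act by contractions, being averages of two unitaries.

  Let $h$ be the vector of least norm in the closed convex hull of the vectors
  $\{u,u\}$, with $u$ unitary. This hull is invariant under
  $\eta \mapsto v \eta v^*$. Hence $v h v^* = h$ for all unitaries $v$, and
  $a h = h a$ for all $a \in \M$. Let $W: \mathcal{H} \to L_2(\A)$ be the
  contraction given by the weak limit along $\U$, and set $\Phi(a) = W(a h)$.

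  We have $\Phi(x y^*) = W(x h y^*)$. So each matrix $[\Phi(x_k x_l^*)]_{k,l}$
  lies in the closed convex hull of the positive matrices
  $[w(x_k u t_j) w(x_l u t_j)^*]_{k,l}$. This proves (i). Together with
  \eqref{eq.A1} it gives $\|\Phi(x x^*)\|_2 \leq C \|x\|_4^2$, and hence the
  upper bound in (ii).

  For the lower bound, fix a projection $e$ and $\epsilon > 0$. Choose convex
  combinations with
  \[
    \Big\| h - \sum_a \lambda_a \{u_a, u_a\} \Big\| \leq \epsilon, \qquad
    \Big\| T(e) - \sum_b \kappa_b \, v_b^* e v_b \Big\|_2 \leq \epsilon,
  \]
  where the $u_a$ and $v_b$ are unitaries. The second choice is possible by
  \eqref{eq.erg}. As $h$ is central, the vector
  $h' = \sum_{a,b} \lambda_a \kappa_b \{v_b u_a, v_b u_a\}$ is also within
  $\epsilon$ of $h$. So $W(e h' e)$ is within $\epsilon$ of $\Phi(e)$. By Mazur's
  theorem there are finitely many weights $\gamma_j \geq 0$, with sum $1$, such
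  that the family
  \[
    y_i = (\lambda_a \kappa_b \gamma_j)^{1/2} \, e \, v_b u_a t_j,
    \qquad i = (a,b,j),
  \]
  satisfies
  \[
    \Big\| \Phi(e) - \sum_i w(y_i) w(y_i)^* \Big\|_2 \leq 2 \epsilon.
  \]
  Since $T(e)$ is central, we also have
  $\| \sum_i y_i^* y_i \|_2 \leq \|T(e)\|_2 + \epsilon$. The random sum
  $S = \sum_i \varepsilon_i y_i$ satisfies $S = e S$ and
  $\EE \|S\|_2^2 = \tau(e)$. By \eqref{eq.A2}, (K) and \eqref{eq.A1},
  \[
    \tau(e) \leq C \, \tau(e)^{1/2} \, \EE \|w(S)\|_4^2
    \leq C \, \tau(e)^{1/2} \big( \|\Phi(e)\|_2 + \|T(e)\|_2 + \epsilon \big).
  \]
  Thus $\|e\|_2 \leq C_0 ( \|\Phi(e)\|_2 + \|T(e)\|_2 )$ for all projections $e$,
  with a fixed constant $C_0$. Now split $e$ into $n$ equivalent projections and
  apply this to one of them, say $e'$. Since $0 \leq \Phi(e') \leq \Phi(e)$ and
  $T(e') = T(e)/n$,
  \[
    n^{-1/2} \|e\|_2 \leq C_0 \big( \|\Phi(e)\|_2 + n^{-1} \|e\|_2 \big).
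  \]
  Any fixed $n \geq 4 C_0^2$ gives the lower bound in (ii).

  In the last case of the statement, $\{x,y\}$ is the constant sequence
  $\rho(x) w(1) w(1)^* \rho(y)^*$. So $\mathcal{H} \subset L_2(\A)$, the map $W$
  is the inclusion, $\M$ acts through $\rho$ on both sides, and $h \geq 0$.
\end{proof}

Applying this lemma twice settles the finite case.

\begin{theorem}
  \label{thm.finite}
  Let $\M$ be of type $\mathrm{II}_1$ with separable predual. If $\M$ factors
  through an injective algebra, then some nonzero corner of $\M$ is injective.
\end{theorem}

\begin{proof}
  Replace $\M$ by the corner given by Lemma \ref{lem.boundary}, and let
  $\Phi: \M \to L_2(\A)$ be the map given by Lemma \ref{lem.central}. Apply Lemma
  \ref{lem.form} to $Q(x,y) = \Phi(x^* y)$. We obtain a $*$-homomorphism $\rho$
  into the injective algebra $\A' = \A \wt \B(\ell_2)$ and a map
  $w'(x) = \rho(x) w'(1)$ with $w'(x)^* w'(y) = \Phi(x^* y) \otimes e_{11}$.

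  The map $w'$ satisfies \eqref{eq.A1}, and it satisfies \eqref{eq.A3} with
  $t_j = 1$. To check \eqref{eq.A2}, let $a = x^* x$, $\delta = \tau(s(x))$ and
  $e_t = \chi_{(t,\infty)}(a)$. As $t e_t \leq a$, we have
  $t \, \tau(e_t)^{1/2} \leq \beta$, where $\beta = C \|\Phi(a)\|_2$. Therefore
  \[
    \|x\|_2^2 = \int_0^\infty \tau(e_t) \, dt
    \leq \int_0^\infty \min\{ \delta, \beta^2 / t^2 \} \, dt
    = 2 \beta \, \delta^{1/2},
  \]
  which is \eqref{eq.A2}.

  Lemma \ref{lem.central}, applied to $w'$, gives $h \in L_2(\A')_+$ commuting
  with $\rho(\M)$, such that $\|\rho(e) h\|_2$ and $\|e\|_2$ are comparable for
  all projections $e$. So $\tau'(a) = \tr(h \rho(a) h)$ is a trace with
  $C^{-1} \tau \leq \tau' \leq C \tau$. In particular it is normal and faithful.
  The formula $U a = \rho(a) h$ defines an isometry
  $U: L_2(\M, \tau') \to L_2(\A')$, which intertwines both the left and the right
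  actions of $\M$. For $y \in \A'$, acting by left multiplication, the operator
  $U^* y U$ commutes with the right action of $\M$ and so belongs to $\M$.
  Moreover $U^* \rho(a) U = a$. Thus $\Id_\M$ is a composition of completely
  positive maps through the injective algebra $\A'$, and $\M$ is injective.
\end{proof}

\section{\bf Stability of injectivity and nuclearity}
\label{S4}

We can now combine the two cases.

\begin{theorem}
  \label{thm.main}
  Let $\M$ and $\N$ be von Neumann algebras, with $\N$ injective. If $\M_*$ is
  isomorphic, as a Banach space, to a complemented subspace of $\N_*$, then $\M$
  is injective.
\end{theorem}

\begin{proof}
  Both the properly infinite and the finite summand of $\M$ factor through $\N$,
  so we may treat them separately.

  If $\M$ is properly infinite, then $\M \cong \M \wt \B(\ell_2)$. By Theorem
  \ref{thm.cb}, $\Id_\M$ is a composition of completely bounded maps through an
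  amplification of $\N$. That algebra is injective, so it is the range of a
  completely contractive projection on some $\B(H)$. By (H), $\M$ is injective.

  Suppose that $\M$ is finite and not injective. It is a direct product of
  algebras with faithful normal tracial states, and one of them is not injective.
  That algebra is the increasing union of its subalgebras with separable predual,
  so one of these, say $\M_1$, is not injective. As $\M_1$ is the range of a
  normal conditional expectation, it factors through $\N$. Remove from $\M_1$ its
  largest injective direct summand. What remains is a nonzero algebra of type
  $\mathrm{II}_1$ with separable predual, which factors through $\N$ and has no
  nonzero injective corner. This contradicts Theorem \ref{thm.finite}.
\end{proof}

\begin{corollary}
  \label{cor.nuclear}
  Let $A$ and $B$ be $C^*$-algebras, with $B$ nuclear. If $A$ is isomorphic, as a
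  Banach space, to a complemented subspace of $B$, then $A$ is nuclear. The same
  conclusion holds if $A^*$ is isomorphic to a complemented subspace of $B^*$.
\end{corollary}

\begin{proof}
  The first hypothesis implies the second. Since $B^{**}$ is injective, Theorem
  \ref{thm.main} shows that $A^{**}$ is injective. Hence $A$ is nuclear.
\end{proof}

In particular, no non-nuclear $C^*$-algebra lies in the isomorphism class of the
CAR algebra, whether or not it has traces. Likewise, the predual of a
non-injective factor of type III is never isomorphic to that of an injective
one. Normality is essential in Theorem \ref{thm.main}, by Pisier's example of
the free group factors.

Theorem \ref{thm.cb} also applies when neither algebra is injective. It reduces
the Banach space classification of properly infinite preduals to their
classification as operator spaces.

\begin{corollary}
  \label{cor.complete}
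  Let $\M$ and $\N$ be properly infinite von Neumann algebras with separable
  preduals. Then $\M_*$ and $\N_*$ are isomorphic as Banach spaces if and only if
  $(\M \oplus \M^\op)_*$ and $(\N \oplus \N^\op)_*$ are completely isomorphic.
\end{corollary}

\begin{proof}
  We use the Pe{\l}czy\'nski decomposition method in the form of
  \cite[Lemma 6.13, Corollary 6.14]{HRS03}. Say that an operator space
  \emph{splits off} another if it is completely isomorphic to a completely
  complemented subspace of it. If the $\ell_1$-sum of countably many copies of
  $X$ splits off $X$, then that sum is completely isomorphic to $X$. If, in
  addition, $X$ and $Y$ split off each other, then they are completely
  isomorphic. The first condition holds for the predual of any properly infinite
  algebra $\PP$, because $\ell_\infty(\PP)$ is the diagonal of
  $\PP \wt \B(\ell_2) \cong \PP$.

  Write $\M^\sharp = \M \oplus \M^\op$, and similarly for $\N$. Suppose that
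  $\M_*$ and $\N_*$ are isomorphic. By Theorem \ref{thm.cb}, $\M_*$ splits off
  $(\N^\sharp \wt \B(H))_*$. Its image is separable, so we may take $H = \ell_2$.
  Hence $\M_*$ splits off $\N^\sharp_*$. Since $\N^\sharp$ is isomorphic to its
  opposite, $\M^\op_*$ splits off $\N^\sharp_*$ too, and therefore so does
  $\M^\sharp_*$. By symmetry $\N^\sharp_*$ splits off $\M^\sharp_*$, and the two
  spaces are completely isomorphic.

  Conversely, $\M^\sharp_*$ is isomorphic as a Banach space to
  $\M_* \oplus \M_*$, and hence to $\M_*$. The same is true for $\N$.
\end{proof}

Both $J$ and $K$ are used in Section \ref{S2}, and our argument does not cover
uncomplemented embeddings. We leave the following open.

\begin{question}
  Let $\M$ be of type III. If $\M_*$ is isomorphic to a subspace of the predual
  of an injective von Neumann algebra, must $\M$ be injective?
\end{question}

\end{document}
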